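\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\bA{\mathbb{A}}
\newcommand\bC{\mathbb{C}}
\newcommand\bD{\mathbb{D}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\sF{\mathscr{F}}
\newcommand\sG{\mathscr{G}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ninv{\textnormal{n-inv}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
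\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\title{A Frobenius theorem for log terminal foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\bQ$-Gorenstein terminal or log terminal foliation, of any rank and on any normal complex variety, is locally induced by an equidimensional holomorphic map. It follows that the minimal log discrepancies of log terminal foliated pairs of rank $r$ are governed by those of ordinary pairs of dimension at most $r+1$. In rank two they satisfy the ascending chain condition, with no bound on the dimension. Resolution of foliation singularities is not used.
\end{abstract}

\maketitle

\section*{Introduction}
The singularities of a foliation $\sF$ are measured by its discrepancies $a(E,\sF)$. One expects a foliation of rank $r$ with mild singularities to behave like an $r$-dimensional variety with mild singularities, even though its leaves are usually transcendental. Two results of Y.-A.~Chen support this: the ascending chain condition (ACC) holds for foliated log canonical thresholds in dimension at most three \cite{Che22}, and for foliated minimal log discrepancies on surfaces \cite{Che23}. Their proofs depend on resolving the foliation and on explicit local descriptions of its singularities.

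The strongest form of the expectation is a Frobenius theorem: near a mild singularity the leaves should be the fibres of a holomorphic map. The classical result of this kind is due to Malgrange.

\begin{thm}[{\cite{Mal76,Mal77}}]
An integrable system of $1$-forms $\omega_1,\dots,\omega_q$ on $(\bC^n,0)$ whose singular set has codimension at least three is generated by exact forms.
\end{thm}

The minimal model program produces singular varieties, and it controls discrepancies instead of codimensions. In that setting a Frobenius theorem is known for terminal foliations of rank one \cite{BM16}. For terminal foliations of co-rank one on threefolds it was obtained by Spicer \cite{Spi20} and by Spicer and Svaldi \cite[Section 5]{SS22}, who also treat some canonical singularities. Other versions on singular spaces are in \cite{CLN08,LS26}; see \cite{CS26} for a survey of the foliated program.

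We treat all ranks, all dimensions and all normal varieties. As usual, $\varepsilon(E)$ is $0$ if the divisor $E$ is invariant and $1$ otherwise.

\begin{defn}\label{defn_main}
Let $\sF$ be a foliation of rank $r$ on a normal variety $X$, with $K_\sF$ Cartier. Let $\fs\subset\cO_X$ be the image of $\Omega^r_X\otimes\cO_X(-K_\sF)\to\cO_X$, where $\Omega^r_X$ is the sheaf of K\"ahler forms. We call $\sF$ \emph{leafwise klt} if $a(E,\sF)>-\varepsilon(E)$ for every divisor $E$ over $X$ whose centre lies in $V(\fs)$. When $K_\sF$ is only $\bQ$-Cartier, we impose this condition on the local index one covers.
\end{defn}

Since $V(\fs)$ has codimension at least two, terminal and log terminal foliations are leafwise klt. The definition also allows log canonical centres that are not contained in $V(\fs)$, such as algebraic leaves.

\begin{thm}\label{main}
Let $\sF$ be a leafwise klt foliation of rank $r$ on a normal complex variety $X$ of dimension $n>r$, and let $x\in X$ be a closed point. Then $\sF$ is induced near $x$ by a holomorphic map
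\[\Phi\colon (X,x)\longrightarrow (Z,z)\]
onto a normal germ of dimension $n-r$, with fibres of pure dimension $r$. The fibre $\Phi^{-1}(z)$ is irreducible. Its normalization is Gorenstein and canonical if $K_\sF$ is Cartier, and is a finite quotient of such a singularity in general.
\end{thm}

The strict inequality is needed. For $\lambda\notin\bQ$, the vector field $x\partial_x+\lambda y\partial_y$ is canonical and has no non-constant holomorphic first integral.

Theorem~\ref{main} connects foliated discrepancies with ordinary ones. Write $\mld(x,\sF,\Delta)$ for the infimum of $a(E,\sF,\Delta)+\varepsilon(E)$ over the divisors with centre $x$.

\begin{thm}\label{main_mld}
Let $(\sF,\Delta)$ be a log canonical foliated pair of rank $r<\dim X$, with coefficients in a set $I\subset[0,1]$, and let $x\in X$ be a closed point. Assume that $a(E,\sF,\Delta)>-\varepsilon(E)$ for all exceptional divisors $E$, or that $\sF$ is leafwise klt.
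\begin{enumerate}
\item The number $\mld(x,\sF,\Delta)$ is an infimum of minimal log discrepancies of analytic log canonical pairs of dimension at most $r+1$ with coefficients in $I\cup\{1\}$.
\item If $r=2$ and $I$ satisfies the descending chain condition, then $\mld(x,\sF,\Delta)$ belongs to an ACC set depending only on $I$.
\end{enumerate}
\end{thm}

For $r\geq3$, part (1) reduces the ACC for these pairs to Shokurov's conjecture for analytic germs in dimension $r+1$. We do not treat arbitrary log canonical pairs.

To prove Theorem~\ref{main} we degenerate $(X,\sF)$ to a cone on which the foliation is still leafwise klt. We find an algebraic leaf through the vertex and show that its local fundamental group is finite. Reeb stability and the Hartogs theorem then give first integrals on the total space of the degeneration. In place of a resolution of $\sF$ we use two properties of foliated log discrepancies: they are convex (Lemma~\ref{sum}), and they can be tested on Koll\'ar components of $X$ (Corollary~\ref{approx}).

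Several ideas are borrowed. The valuative formula for discrepancies is a form of Temkin's K\"ahler seminorm \cite{Tem16}. Counting jets along leaves goes back to \cite{BM16}. Approximation by Koll\'ar components and the use of bounded complements come from \cite{LX20,Xu20}. We also use sums of filtrations as in \cite{XZ21}, generic limits as in \cite{Kol08,dFEM11}, and basis type divisors as in \cite{FO18}.

Section 1 collects notation and known results. Section 2 develops the Wronskian inequalities, and Section 3 reduces to Koll\'ar components. The cone is constructed in Section 4 and its leaf in Section 5. The last two sections prove Theorems~\ref{main} and~\ref{main_mld}.

\section{Preliminaries}
Throughout, $X=\Spec R$ is a normal complex affine variety of dimension $n$ with function field $K$, unless stated otherwise. For a closed point $x$ with ideal $\fm$ and an algebraically closed field $k\supset\bC$, we write $\widehat R_k$ for the $\fm$-adic completion of $R\otimes k$. Valuations are real and trivial on constants. We identify a divisor $E$ with $\ord_E$.

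\subsection{Brackets and leaves}
A \emph{bracket} of order $r$ is a non-zero rational polyvector field $\Pi=\partial_1\wedge\dots\wedge\partial_r$ whose factors span a foliation. We write $\Pi(f)=\det(\partial_if_j)$ for $f=(f_1,\dots,f_r)$. The letter $\Lambda$ always denotes a bracket of order $n$.

A bracket is \emph{regular} if $\Pi(R^r)\subset R$. Its values then generate an ideal $\fs=\fs(\Pi)$, and we put $X^\circ=X\setminus V(\fs)$. A generator of $\cO_X(-K_\sF)$ is a regular bracket, with $\fs$ as in Definition~\ref{defn_main}. Where $\Pi(f)$ is a unit, Cramer's rule gives commuting regular derivations with
\begin{equation}\label{frame}
\partial_if_j=\delta_{ij},\qquad \Pi=\Pi(f)\,\partial_1\wedge\dots\wedge\partial_r.
\end{equation}
Their flows identify $X^\circ$ locally with $\bD^r\times T$, where $\bD$ is a disc and $T$ is a normal germ.

An ideal is \emph{invariant} if it is preserved by all derivations $\Pi(f_1,\dots,f_{r-1},\cdot)$ with $f_i\in R$. An invariant subvariety of dimension less than $r$ lies in $V(\fs)$. A \emph{leaf} at $x$ is an irreducible invariant analytic germ $W\not\subset V(\fs)$ of dimension $r$. A \emph{formal leaf} is defined in the same way in $\Spec\widehat R_k$. The set $W^\circ=W\cap X^\circ$ is smooth, and $\Pi$ induces a bracket $\Pi_W$ of top order on $W$.

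\subsection{Log discrepancies of valuations}
For a valuation $v$ of $K$ put
\[A_\Pi(v)=\sup_{f_1,\dots,f_r\in K^*}\Big(\sum_i v(f_i)-v(\Pi(f))\Big).\]
It is enough to take $f_i\in R$, by additivity of $d\log$. This function is lower semicontinuous for pointwise convergence. If $\Pi$ is regular, $v\ge0$ on $R$ and $v(\fs)=0$, then $A_\Pi(v)\geq0$.

A derivation $\partial$ is \emph{logarithmic} along $v$ if $v(\partial f)\geq v(f)$ for all $f$. If $\Pi=g\,\partial_1\wedge\dots\wedge\partial_r$ with all $\partial_i$ logarithmic, then $A_\Pi(v)\leq-v(g)$. By Seidenberg's theorem, derivations extend to normalizations. So a derivation preserving a domain and an ideal is logarithmic along the Rees valuations of that ideal, and along their extensions to finite field extensions. In particular, let $W$ be an algebraic or formal leaf and let $u_W$ be a Rees valuation of its ideal at its generic point. Then the derivations \eqref{frame} are logarithmic along $u_W$, and $A_\Pi(u_W)=0$.

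For a proper log smooth model $(Y,D_Y)$ of $K$, let $\fa_Y(\Pi)$ be the fractional ideal $\Pi(\Omega^r_Y(\log D_Y))$. Any finite set of forms $d\log f_i$ is logarithmic on some model, so
\[A_\Pi(v)=\sup_Y\big(-v(\fa_Y(\Pi))\big).\]
If $v$ is monomial on $(Y,D_Y)$, the sections of $T_Y(-\log D_Y)$ are logarithmic along $v$, and hence $A_\Pi(v)=-v(\fa_Y(\Pi))$. We record three consequences.
\begin{itemize}
\item $A_\Pi$ is rational piecewise linear on each cone of monomial valuations.
\item If $\Pi$ generates $\cO_X(-K_\sF)$, then $A_\Pi(E)=a(E,\sF)+\varepsilon(E)$. If $\Lambda$ generates $\cO_X(-K_X)$, then $A_\Lambda$ is the log discrepancy function $A_X$ of \cite{JM12}.
\item $A_\Pi(v)$ is unchanged when $v$ is extended to a finite extension of $K$. Indeed, for large $D_Y$ the normalization of $Y$ in the extension is log \'etale over $Y$, and any given non-zero function on it is a unit outside the boundary.
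\end{itemize}

We call $v$ \emph{tempered} if $A_\Lambda(v)<\infty$. This does not depend on $\Lambda$. Put $\fb_Y=\fa_Y(\Pi)\,\fa_Y(\Lambda)^{-1}$.

\begin{lem}\label{tempered}
Let $v$ be tempered. The numbers $v(\fb_Y)$ increase with the model, and their supremum is $A_\Lambda(v)-A_\Pi(v)$. If $v$ is non-trivial, it is a pointwise limit of divisorial valuations $v'$ with the same centre on $X$ such that $A_\Pi(v')\to A_\Pi(v)$.
\end{lem}
\begin{proof}
The ideal $\fb_Y$ consists of the values of the form $\Pi\,\lrcorner\,\Lambda^{-1}$ on $\bigwedge^{n-r}T_Y(-\log D_Y)$. These lattices shrink on higher models, which gives the first assertion. Let $v'$ be the monomial retraction of $v$ to a higher model $Y'$ on which $\fb_Y$ and $\Lambda$ are monomial. Then
\[A_\Pi(v')=A_\Lambda(v')-v'(\fb_{Y'})\leq A_\Lambda(v)-v(\fb_Y).\]
Now use lower semicontinuity, and approximate the weights of $v'$ by rational numbers.
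\end{proof}

The definition of $A_\Pi$ and its piecewise linearity also apply on log resolutions of $\Spec\widehat R_k$, using continuous derivations; see \cite{Tem08} and \cite[Appendix]{dFEM11}. Restricting a valuation to $K$ does not increase $A_\Pi$. In particular, a divisor over $\Spec\widehat R_k$ restricts to a tempered valuation of $K$.

\begin{defn}
A regular bracket $\Pi$ is \emph{klt} if $A_\Pi(E)>0$ for every divisor $E$ over $X$ with $E(\fs)>0$.
\end{defn}

A klt bracket has no divisorial zeros. Thus klt brackets are exactly the generators of $\cO_X(-K_\sF)$ for leafwise klt foliations. If $Y\to X$ is dominant and generically finite and a klt bracket on $X$ is regular on $Y$, then it is klt on $Y$.

\subsection{Initial brackets}
Let $w$ be divisorial, and let $K_w$ be the fraction field of $\gr_wK$. Write $\Pi=g\,\partial_1\wedge\dots\wedge\partial_r$, where the $\partial_i$ form a basis of the logarithmic derivations tangent to $\Pi$. Then $w(g)=-A_\Pi(w)$, and the $\partial_i$ induce independent derivations $\bar\partial_i$ of $K_w$ of degree zero. We obtain a homogeneous bracket
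\[\Pi_w=\ini(g)\,\bar\partial_1\wedge\dots\wedge\bar\partial_r\]
of degree $-A_\Pi(w)$. It preserves $\gr_wR$ if $\Pi$ is regular.

\begin{lem}\label{perturb}
Let $u$ be a divisor of $K_w$. For small rational $\tau>0$ there are divisorial valuations $w_\tau$ of $K$ with the following property. For any given $f$ and $\Pi$, and all sufficiently small $\tau$,
\[w_\tau(f)=w(f)+\tau u(\ini f),\qquad A_\Pi(w_\tau)\leq A_\Pi(w)+\tau A_{\Pi_w}(u).\]
\end{lem}
\begin{proof}
We take $w=\ord_S$. Replace $u(h)$ by the minimum of $u$ on the homogeneous components of $h$. By multilinearity this does not increase $A_{\Pi_w}$. On a suitable model, $u|_{\bC(S)}$ is a multiple, possibly zero, of a divisor $\{\rho=0\}$ on $S=\{\sigma=0\}$. Let $w_\tau$ be monomial in $(\sigma,\rho)$ with weights $(1+\tau u(\ini\sigma),\tau u(\ini\rho))$. This gives the first formula. Applying it to generators of $\fa_Y(\Pi)$ gives the second.
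\end{proof}

\subsection{Results from the literature}
When we call $X$ \emph{Gorenstein klt}, we also assume that $\Lambda$ generates $\cO_X(-K_X)$. A \emph{Koll\'ar valuation} at a point $\xi\in X$ is a positive multiple of the exceptional divisor of a plt blow-up of $\Spec\cO_{X,\xi}$.

\begin{thm}\label{kollar}
Let $X$ be Gorenstein klt.
\begin{enumerate}
\item The log canonical threshold of an $\fm_\xi$-primary ideal is computed by a Koll\'ar valuation. For a Koll\'ar valuation $w$, the cone $X_w=\Spec\gr_w\cO_{X,\xi}$ is klt and $\Lambda_w$ generates its anticanonical sheaf \textup{\cite[Section 2]{LX20}}.
\item There is an integer $M=M(n)$ such that each Koll\'ar valuation at a closed point is a log canonical place of a pair $(X,\frac1M\dv g)$, $g\in R$, which is log canonical at that point \textup{\cite[Theorem 1.8]{Bir19}}. Every divisorial log canonical place of such a pair, centred at that point, has a finitely generated algebra of valuation ideals \textup{\cite{BCHM}}.
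\item A sequence of Koll\'ar valuations $w_j$ at $\xi$, with $A_X(w_j)$ bounded above and $w_j(\fm_\xi)$ bounded away from zero, has a quasi-monomial limit point centred at $\xi$ \textup{\cite[Section 3]{Xu20}}.
\end{enumerate}
\end{thm}

For non-closed $\xi$, one applies these results to the geometric generic fibre of a projection $X\to\bA^{\dim\bar\xi}$.

Let $w$ be a Koll\'ar valuation at a closed point, with value group $\bZ$. The associated degeneration is
\begin{equation}\label{rees}
\cX=\Spec\bigoplus_{d\in\bZ}\{f\in R: w(f)\geq d\}\,t^{-d}\longrightarrow\bA^1_t .
\end{equation}
The bracket $t^{A_\Pi(w)}\Pi$ is regular on $\cX$. It kills $t$ and restricts to $\Pi_w$ on the central fibre $X_w$.

For a boundary $B$, let $B^{\ninv}$ be its non-invariant part. ``Pseudo-effective over $Z$'' refers to the generic fibre.

\begin{thm}[{\cite[Theorem 1.3]{CP19}}]\label{CP}
Let $(Y,B)$ be a projective log smooth pair with rational coefficients in $[0,1]$. Let $\sG$ be a foliation on $Y$ and $Y\to Z$ a surjective morphism to a projective variety. If $K_Y+B$ is pseudo-effective over $Z$, then so is $K_\sG+B^{\ninv}$.
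\end{thm}

The cited theorem says that quotients of the orbifold cotangent sheaf have pseudo-effective determinant when $K_Y+B$ is pseudo-effective, and $K_\sG+B^{\ninv}$ is such a determinant. For the relative form, add to $B$ a small general ample divisor and the pullback of a sufficiently ample general divisor on $Z$.

\begin{thm}\label{connection}
Let $V$ be a normal variety with an integrable algebraic connection on a smooth dense open set $V^\circ$.
\begin{enumerate}
\item If the connection is irregular along a prime divisor $Q\subset V$, then so is its pullback to any disc that meets $V^\circ$ and is centred at a general point of $Q$ \textup{\cite[Section 5.2]{Ked11}}.
\item If it is regular along every prime divisor of $V$, then it is regular along every divisor over $V$ \textup{\cite[II.4.1]{Del70}, \cite{And07}}.
\end{enumerate}
\end{thm}

Here regularity along a divisor means that some lattice is stable under the logarithmic derivations.

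\section{Wronskians and filtrations}
We will have to degenerate valuations, and the limits are only filtrations. The inequality defining $A_\Pi$ is too weak to recover valuations from such limits. We therefore use its higher order versions.

Write $\Pi=g\,\partial_1\wedge\dots\wedge\partial_r$, and put $N=\binom{m+r}{r}$ and $c_m=\binom{m+r}{r+1}$. Define
\[\Wr_m(F_1,\dots,F_N)=g^{c_m}\det\big(\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}F_j\big)_{|\alpha|\leq m,\ j\le N}.\]
This does not depend on the $\partial_i$, because the bundle of $m$-jets along the leaves has determinant $c_mK_\sF$. If $\Pi$ is regular, then $\Wr_m$ preserves $R$, as one checks in codimension one. By \eqref{frame}, the Wronskian of the monomials $f^\alpha$ with $|\alpha|\le m$ is a non-zero constant times $\Pi(f)^{c_m}$.

A \emph{filtration} is a function $\chi\colon R\to[0,\infty]$ with $\chi(0)=\infty$, $\chi(\bC^*)=0$, $\chi(fg)\geq\chi(f)+\chi(g)$ and $\chi(f+g)\geq\min\{\chi(f),\chi(g)\}$. Then $\bar\chi(f)=\lim\chi(f^m)/m$ is also a filtration. We say that $\chi$ has \emph{defect at most $a$} for $\Pi$ if
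\[\chi(\Wr_m(F_1,\dots,F_N))\geq\sum_j\chi(F_j)-a\,c_m\qquad\text{for all $m$ and all $F_j\in R$.}\]
A tempered valuation $v$ has defect at most $A_\Pi(v)$. For divisorial $v$ this follows by choosing the $\partial_i$ logarithmic. The general case follows from Lemma~\ref{tempered}.

In this section $R$ may be replaced by a localization.

\begin{lem}\label{shilov}
Let $\chi$ be a filtration such that $\bar\chi$ is finite on $R\setminus\{0\}$. Suppose that $\chi$ has defect at most $a_i$ for regular brackets $\Pi_i$, one of which is $\Lambda$. Then for each non-zero $h\in\fs(\Lambda)$ there is a valuation $u\geq\chi$ with $u(h)=\bar\chi(h)$ and $A_{\Pi_i}(u)\leq a_i$ for all $i$.
\end{lem}
\begin{proof}
We drop the index $i$. Apply the defect inequality to the monomials $f^\alpha$, divide by $c_m=\sum_{|\alpha|\le m}\alpha_1$, and let $m\to\infty$. We find that $\psi=\bar\chi$ satisfies
\begin{equation}\label{shift}
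\psi(\Pi(f))\geq\sum_j\psi(f_j)-a,\qquad\psi(g^m)=m\psi(g).
\end{equation}

Let $\psi$ be any filtration satisfying \eqref{shift}, and let $\psi(g)<\infty$. The increasing limit
\[\psi_g(f)=\lim_m\big(\psi(fg^m)-m\psi(g)\big)\]
is a filtration. It satisfies $\psi_g\geq\psi$ and $\psi_g(fg)=\psi_g(f)+\psi(g)$. It also satisfies \eqref{shift}, because
\[g^{2rm}\,\Pi(f)=2g^{rm}\,\Pi(g^mf_1,\dots,g^mf_r)-\Pi(g^{2m}f_1,\dots,g^{2m}f_r).\]

Consider the filtrations $\psi\geq\bar\chi_h$ that satisfy \eqref{shift} and $\psi(hf)=\bar\chi(h)+\psi(f)$ for all $f$. By Zorn's lemma there is a maximal one, $u$. Then $u=u_g$ whenever $u(g)<\infty$, so $u$ is multiplicative. The prime ideal $\{u=\infty\}$ is $\Lambda$-invariant and does not contain $h\in\fs(\Lambda)$. Hence it is zero.
\end{proof}

\begin{lem}\label{sum}
Let $v,v'$ be tempered valuations centred at a closed point of a Gorenstein klt variety. There is a tempered valuation $u$ such that $u\geq v+v'$ on $R$ and $A_\Pi(u)\leq A_\Pi(v)+A_\Pi(v')$ for every regular bracket $\Pi$.
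\end{lem}
\begin{proof}
Put
\begin{equation}\label{sumfil}
\chi(F)=\sup\Big\{\min_j\big(v(F_j)+v'(F_j)\big): F=\sum_jF_j,\ F_j\in R\Big\}.
\end{equation}
By multilinearity of $\Wr_m$, its defect is at most $A_\Pi(v)+A_\Pi(v')$. By Izumi's inequality $v+v'$, and hence $\chi$, is bounded above by a divisorial valuation centred at the point. Apply Lemma~\ref{shilov}.
\end{proof}

\begin{lem}\label{specialize}
Let $\Pi$ and $\Lambda$ be regular. Let $w$ be a divisorial valuation such that $\gr_wR$ is normal and essentially of finite type. Let $v$ be tempered, with $0\leq v\leq C|w|$ on $R$. Denote by $\cS$ the set of valuations $u\geq0$ on $\gr_wR$ such that
\[u(\ini f)\geq v(f)\ \ (f\in R),\qquad A_{\Pi_w}(u)\leq A_\Pi(v),\qquad A_{\Lambda_w}(u)\leq A_\Lambda(v).\]
Then $\cS\neq\emptyset$, and $\inf_{u\in\cS}u(h)\leq C\deg h$ for all $h\neq0$. Here $\deg h$ is the largest absolute value of a degree occurring in $h$.
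\end{lem}
\begin{proof}
For homogeneous $h$ put $\chi(h)=\sup\{v(f):\ini f=h\}$. In general take the minimum over the homogeneous components. Then $\bar\chi\leq C\deg$. The Wronskian of the $\ini F_j$ for $\Pi_w$ is the class of $\Wr_m(F_1,\dots,F_N)$ in degree $\sum w(F_j)-c_mA_\Pi(w)$, and similarly for $\Lambda$. So $\chi$ inherits the defects of $v$. Fix a non-zero $h_0\in\fs(\Lambda_w)$, apply Lemma~\ref{shilov} to $h^mh_0$, and let $m\to\infty$.
\end{proof}

A \emph{cone} is the spectrum of a normal finitely generated $\bZ_{\geq0}$-graded domain with degree zero part $\bC$. Taking $w=-\deg$ in Lemma~\ref{specialize} gives the following.

\begin{cor}\label{transport}
Let $\Pi$ be a homogeneous regular bracket on a cone, and let $v$ be a divisorial valuation centred on the cone. There is a tempered valuation $u\geq0$ with $A_\Pi(u)\leq A_\Pi(v)$ and $u(F^{\mathrm{top}})\geq v(F)$ for all $F$, where $F^{\mathrm{top}}$ is the component of highest degree.
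\end{cor}

\section{Reduction to Koll\'ar components}
\subsection{The ambient variety}

\begin{prop}\label{model}
Let $(\sF,\Delta)$ be a log canonical foliated pair on $X$. There is a projective birational morphism $\pi\colon Y\to X$, with $Y$ $\bQ$-factorial and klt, such that $a(E,\sF,\Delta)=-\varepsilon(E)$ for every $\pi$-exceptional divisor $E$.
\end{prop}
\begin{proof}
Take a log resolution with reduced exceptional divisor $D$, and run a $(K+D)$-MMP over $X$ with ample scaling. By \cite{BCHM}, it terminates or its scaling numbers tend to zero. After finitely many steps we therefore reach a $\bQ$-factorial dlt pair $(Y,D)$ such that $K_Y+D$ is a limit of divisors movable over $X$. Write
\[K_{\sF_Y}+\pi_*^{-1}\Delta+D^{\ninv}=\pi^*(K_\sF+\Delta)+G,\]
where $G\geq0$ is exceptional. Suppose $G\neq0$. By the negativity lemma, $G|_S$ is not pseudo-effective over $\pi(S)$ for some component $S$ of $D$. On the other hand, $(K_Y+D)|_S=K_S+\Theta$ is pseudo-effective over $\pi(S)$.

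At a general point of a prime divisor of $S$, the pair $(Y,D)$ is log smooth or a cyclic quotient of a log smooth pair. On the smooth chart, a generator of $-(K_{\sF_Y}+D^{\ninv})$ is a logarithmic polyvector field that does not vanish along $S$. The map $T_Y(-\log S)|_S\to T_S$ has trivial kernel of rank one. So this field induces a non-zero logarithmic polyvector field of order $r$ or $r-1$ on the chart of $S$. If $\sG$ is the foliation it defines, it follows that
\[(K_{\sF_Y}+D^{\ninv})|_S\sim_\bQ K_\sG+\Theta^{\ninv}+(\text{an effective divisor}).\]
Apply Theorem~\ref{CP} on a compactified log resolution of $(S,\Theta)$, giving the exceptional divisors coefficient one, and push forward. We find that $G|_S$ is pseudo-effective over $\pi(S)$, a contradiction.
\end{proof}

\subsection{A monotonicity property}

\begin{prop}\label{key}
Let $\Pi$ be a regular bracket on a Gorenstein klt variety $X$, and let $w$ be a Koll\'ar valuation at $\xi$. Let $D=\lambda\dv g$ be an effective $\bQ$-divisor such that $(X,D)$ is log canonical and $w(D)=A_X(w)$. If $v$ is tempered and $0\leq v\leq w$ on $\cO_{X,\xi}$, then
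\[v(D)-A_\Pi(v)\leq w(D)-A_\Pi(w).\]
\end{prop}
\begin{proof}
Rescale so that $w$ has value group $\bZ$. Put $R_0=\gr_w\cO_{X,\xi}$ and $g_0=\ini g$. Let $\cS$ be the set given by Lemma~\ref{specialize}, with $C=1$.

\emph{Step 1: a measure on $\cS$.} For $u\in\cS$ and $0\neq h\in R_0$ we have $0\leq u(h)\leq A_X(v)/\lct(X_w;h)$. The conditions defining $\cS$ are closed, so $\cS$ is compact. The continuous functions $u\mapsto u(h)-\deg h$ form an additive semigroup, and none of them is everywhere positive. By the Hahn--Banach theorem there is a Radon probability measure $\mu$ on $\cS$ such that
\begin{equation}\label{measure}
\int u(h)\,d\mu(u)\leq\deg h\qquad(0\neq h\in R_0).
\end{equation}

\emph{Step 2: a function of small degree.} Fix a model $Y_0$ of $K_w$, and let $\fb=\fb_{Y_0}$ be the ideal attached to $\Pi_w$ and $\Lambda_w$. Let $Z$ be a projective model of the residue field of $\xi$. Choose a projective log smooth model $(Y,D_Y)$ above $Y_0$ and mapping to $Z$, whose generic fibre dominates the projective cone $X_w\cup S_\infty$. We may assume that $\fb$ is monomial on $Y$, and that $D_Y$ contains the pullback of $S_\infty$ and the divisors of $g_0$, $\Lambda_w$ and $\Pi_w$. From now on we only consider divisors that dominate $Z$.

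By Lemma~\ref{perturb} and log canonicity, $b(E)=A_{\Lambda_w}(E)-\lambda E(g_0)$ is non-negative. Put $B=\sum\max\{1-b(E),0\}E$. Over the generic point of $Z$ we have $K_Y\sim_\bQ\sum(b(E)-1)E$, so $K_Y+B$ is pseudo-effective over $Z$. By Theorem~\ref{CP}, so is
\[L=\sum_E\big(A_{\Pi_w}(E)-\varepsilon(E)\min\{b(E),1\}\big)E .\]
Since $S_\infty$ is ample on the projective cone, for rational $\epsilon>0$ there are a sufficiently divisible $\ell$ and $F\in K_w^*$ with
\[\dv F+\ell(L+\epsilon S_\infty)\geq0,\]
where $S_\infty$ is pulled back to $Y$.

For a prime divisor $E$ of $X_w$ we have $A_{\Pi_w}(E)\leq\varepsilon(E)$ and $b(E)=1-\lambda E(g_0)$. Its coefficient in $L$ is thus at most $\lambda E(g_0)$, and so $h=Fg_0^{\ell\lambda}$ lies in $R_0$. As $\ord_{S_\infty}=-\deg$ and $A_{\Pi_w}(S_\infty)=-A_\Pi(w)$, we get
\[\deg h\leq\ell\big(w(D)-A_\Pi(w)+\epsilon\big).\]

\emph{Step 3: conclusion.} For $u\in\cS$, Lemma~\ref{tempered} gives
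\[\frac{u(F)}{\ell}\geq-\sum_{E\subset D_Y}u(E)A_{\Pi_w}(E)\geq-\sum_{E\subset D_Y}u(E)\big(A_{\Lambda_w}(E)-E(\fb)\big)\geq-A_{\Lambda_w}(u)+u(\fb).\]
Here $u(E)$ is the value of $u$ on a local equation of $E$. Also $\lambda u(g_0)\geq v(D)$. Substitute $h$ in \eqref{measure} and let $\epsilon\to0$:
\[v(D)+\int\big(u(\fb)-A_{\Lambda_w}(u)\big)\,d\mu\leq w(D)-A_\Pi(w).\]
As $Y_0$ varies, the continuous functions $u\mapsto u(\fb)$ increase to $A_{\Lambda_w}-A_{\Pi_w}$. Monotone convergence holds for such nets because $\mu$ is a Radon measure. Since $A_{\Pi_w}\leq A_\Pi(v)$ on $\cS$, the result follows.
\end{proof}

\begin{cor}\label{approx}
Let $\Pi$ be regular on a Gorenstein klt variety, and let $v$ be a non-trivial tempered valuation centred at $\xi$. For every $\epsilon>0$ there is a Koll\'ar valuation $w$ at $\xi$ with
\[w\geq(1-\epsilon)v\ \text{ on }\cO_{X,\xi},\qquad A_X(w)\leq A_X(v),\qquad A_\Pi(w)\leq A_\Pi(v)+\epsilon .\]
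If $v$ is divisorial and its algebra of valuation ideals is finitely generated, we may take $\epsilon=0$.
\end{cor}
\begin{proof}
Let $\fa_m=\{v\geq m\}\subset\cO_{X,\xi}$. Let $w$ be a Koll\'ar valuation computing $\lct(\fa_m)$, scaled so that $w(\fa_m)=m$. Then $A_X(w)=m\lct(\fa_m)\leq A_X(v)$. After shrinking $X$, general members of $\fa_m$ give a log canonical pair $(X,D)$ with $A_X(w)=w(D)\leq v(D)$.

Let $J$ be the Jacobian ideal of $X$, and let $b\geq A_X(v)$ be an integer. The asymptotic multiplier ideal $\mathcal J(\fa_\bullet^{m+b})$ lies in $\fa_m$. Subadditivity \cite{Tak06} therefore gives $J^j\fa_{j(m+b)}\subset\fa_m^j$ for all $j$. Hence $w\geq\theta v$ with $\theta=(m-w(J))/(m+b)$. Since $w(J)\leq A_X(v)/\lct(J)$, we have $\theta\to1$ as $m\to\infty$. Proposition~\ref{key}, applied to $\theta v$, yields
\[A_\Pi(w)\leq\theta A_\Pi(v)+(1-\theta)A_X(v).\]
In the finitely generated case, choose $m$ with $\fa_{jm}=\fa_m^j$ for all $j$. Then we can take $\theta=1$.
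\end{proof}

\subsection{Consequences for klt brackets}

\begin{prop}\label{positive}
Let $\Pi$ be a klt bracket on a normal affine variety $X$.
\begin{enumerate}
\item If $v$ is tempered, centred on $X$, and $v(\fs)>0$, then $A_\Pi(v)>0$. The same holds for divisors over $\Spec\widehat R_k$.
\item There is at most one formal leaf in $\Spec\widehat R_k$. In particular, there is at most one leaf at each point.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The bracket is regular on the model of Proposition~\ref{model} and on its local canonical covers. So we may assume that $X$ is Gorenstein klt. Suppose $A_\Pi(v)\leq0$. Corollary~\ref{approx}, Theorem~\ref{kollar}(3) and lower semicontinuity give a quasi-monomial valuation with the same centre and $A_\Pi\leq0$. As $A_\Pi$ is rational piecewise linear, there is a divisorial one, which is a contradiction. For a divisor over $\Spec\widehat R_k$, restrict it to $K$.

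(2) Let $W\neq W'$ be formal leaves. Define $\chi$ on $\widehat R_k$ by \eqref{sumfil}, using $u_W$ and $u_{W'}$. It has defect at most $0$ for $\Pi$, and finite defect for a regular $\Lambda$. By Izumi's theorem, $\bar\chi$ is finite on non-zero elements. The intersection $W\cap W'$ is invariant of dimension less than $r$, so it lies in $V(\fs)$. Hence $\bar\chi>0$ on $\fs$. Lemma~\ref{shilov}, applied to $\chi|_R$, now contradicts (1).
\end{proof}

\section{Degeneration to a cone}
In this section $X$ is Gorenstein klt, $\Pi$ is a klt bracket of order $r<n$, and $x$ is a closed point. Fix algebra generators $x_1,\dots,x_N\in\fm$ of $R$.

\subsection{Limits of Koll\'ar valuations}
A bound on $A_\Pi$ does not bound $A_X$, so minimizing sequences for $A_\Pi$ need not lie in a bounded family. We control them by convexity. We use sequences of functions $\psi_j$ of one of two types.
\begin{enumerate}
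\item[(a)] $\psi_j(v)=v(\mathfrak c_j)$, where the $\mathfrak c_j$ are non-zero ideals generated in a fixed finite-dimensional subspace of $R$.
\item[(b)] $\psi_j(v)=\min_I\big(A_X(v)-A_{\Lambda(x_I,\cdot)}(v)\big)$, where $x_I$ runs over the algebraically independent $(r+1)$-tuples of generators.
\end{enumerate}
If $n=r+1$, then $\Lambda(x_I)$ is a function and we read $A_{\Lambda(x_I)}(v)=-v(\Lambda(x_I))$. For a divisor $E$, the $I$-th term in (b) is the order of $dx_I$ as a logarithmic form along $E$. For an algebraic divisor centred at $x$, this is the log discrepancy of its restriction to $\Spec\bC[x_I]$.

\begin{lem}\label{limit}
Let $w_j$ be Koll\'ar valuations at $x$ with $w_j(\fm)=1$.
\begin{enumerate}
\item Suppose that $\psi_j=\psi$ is independent of $j$ and that $\psi(w_j)/A_\Pi(w_j)\to\infty$. Then for some $k$ there is a divisor $E$ over $\Spec\widehat R_k$ with $A_\Pi(E)=0<\psi(E)$.
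\item Let $\delta\in\bQ_{>0}$, and suppose that $F_j=A_\Pi-\delta\psi_j$ is non-negative on tempered valuations centred at $x$. Then there is a number $c$ such that, for infinitely many $j$, we have $F_j(w_j)\geq c=F_j(w'_j)$. Here $w_j'$ is divisorial, $w'_j(\fm)=1$, and its algebra of valuation ideals is finitely generated.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $g_j$ for $w_j$ as in Theorem~\ref{kollar}(2). Fix a non-principal ultrafilter, to which ``almost all $j$'' will refer, and let $k$ be the ultrapower of $\bC$. The $g_j$ have a generic limit $g\in\widehat R_k$, and $(\Spec\widehat R_k,\frac1M\dv g)$ is log canonical \cite{dFEM11}. The $\psi_j$ have a limit $\psi$ of the same type over $k$. The log canonical places of the limit pair form a finite rational cone complex $\Sigma$, on which $A_\Pi$ and $\psi$ are rational piecewise linear. Put $\Sigma_1=\Sigma\cap\{v(\fm)=1\}$.

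We claim that $\Sigma_1\neq\emptyset$. Otherwise the threshold $\gamma$ of $\fm$ with respect to the limit pair is positive, and is computed by a divisor centred at $x$. By $\fm$-adic semicontinuity of thresholds \cite{Kol08,dFEM11}, the pair $(X,\frac1M\dv g_j+\gamma\cdot\fm)$ is then log canonical at $x$ for almost all $j$. This is impossible, since $w_j$ is a log canonical place of $(X,\frac1M\dv g_j)$.

For an integer $l$ put
\[\Sigma_j(l)=\{v: v(\fm)=1,\ MA_X(v)=v(g_j)\leq l\},\qquad \Sigma(l)=\Sigma_1\cap\{v(g)\leq l\}.\]
These are the normalized log canonical places of the $\fm$-primary ideals $(g_j)+\fm^l$ and $(g)+\fm^l$, with exponent $1/M$. They can be computed without completing, and so can $A_\Pi$ on them, since $R\otimes k$ is dense in $\widehat R_k$. Spread out a log resolution over $k$ together with the finitely many ideals that compute $A_\Pi$ and $\psi$. For fixed $l$ and almost all $j$, this identifies $\Sigma(l)$ with $\Sigma_j(l)$, compatibly with $A_\Pi$ and with $\psi,\psi_j$.

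In case (2), it follows that $F=A_\Pi-\delta\psi\geq0$ on $\Sigma_1$. In case (1), suppose that no such $E$ exists. We have $A_\Pi\geq0$ on $\Sigma$ by Proposition~\ref{positive}. Checking on the rays of a subdivision then gives $F\geq0$ for some rational $\delta>0$.

In both cases $F$ is rational piecewise linear and bounded below on $\Sigma_1$. So it attains its minimum $c\geq0$ at a rational point of some $\Sigma(l)$. For almost all $j$, the minimum of $F_j=A_\Pi-\delta\psi_j$ on $\Sigma_j(l+1)$ is then $c$, and it is attained at a divisorial $w'_j\in\Sigma_j(l)$.

Suppose that $F_j(w_j)<c$ for such a $j$. Apply Lemma~\ref{sum} to $(1-\theta)w'_j$ and $\theta w_j$, with $\theta>0$ small. The resulting valuation $u$ satisfies $u(\fm)\geq1$ and
\[MA_X(u)\leq(1-\theta)w'_j(g_j)+\theta w_j(g_j)\leq u(g_j).\]
By log canonicity, equality holds throughout. Hence $u/u(\fm)\in\Sigma_j(l+1)$. Moreover, for either type of $\psi_j$ we get $\psi_j(u)\geq(1-\theta)\psi_j(w_j')+\theta\psi_j(w_j)$. Thus $F_j(u)<c\leq c\,u(\fm)$, a contradiction.

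So $F_j(w_j)\geq c$ for almost all $j$. This proves (2), and it contradicts the hypothesis of (1).
\end{proof}

\subsection{Choice of the degeneration}

\begin{prop}\label{degeneration}
There is a Koll\'ar valuation $w$ at $x$ such that $\Pi_w$ is klt on $X_w$.
\end{prop}
\begin{proof}
Below, $v$ ranges over the tempered valuations centred at $x$.

\emph{Step 1: a uniform bound.} By Lemma~\ref{limit}(1) and Proposition~\ref{positive}(1), the ratio $v(\fs)/A_\Pi(v)$ is bounded on Koll\'ar valuations. By Corollary~\ref{approx} it is bounded for all $v$.

The ideal $\fs$ is generated by the finitely many non-zero $\Pi(f)$, where $f$ is an $r$-tuple of the $x_i$. For one of them, $v(\Pi(f))/A_\Pi(v)$ is bounded. Otherwise, for each $f$ we could choose a valuation with $v(\Pi(f))\geq1$ and $A_\Pi(v)$ arbitrarily small. Adding these by Lemma~\ref{sum} would contradict the bound for $\fs$.

Fix such an $f$. By the chain rule, the restriction of $v$ to $\bC[f]$ has log discrepancy at most $A_\Pi(v)+v(\Pi(f))$. Izumi's inequality on $\bA^r$ gives an integer $C$ with
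\begin{equation}\label{izumi}
v(P(f))\leq C\deg P\cdot A_\Pi(v)\qquad\text{for all polynomials }P\neq0 .
\end{equation}

\emph{Step 2: an extremal valuation.} Let $V$ be the space of polynomials in $f$ of degree at most $m$. We choose $m$ so large that
\begin{equation}\label{choice}
e^{\,r-1}\leq\tfrac12\dim V=\tfrac12\tbinom{m+r}{r},\qquad\text{where } e=2Crm+1 .
\end{equation}
For a basis $\mathcal B$ of $V$, let $v(\mathcal B)$ be the average of the values of $v$ on $\mathcal B$. Put $\delta=1/(Cm)$. By \eqref{izumi},
\[c=\inf_{v,\mathcal B}\frac{A_\Pi(v)-\delta\,v(\mathcal B)}{v(\fm)}\geq0 .\]
By Corollary~\ref{approx}, the infimum may be taken over Koll\'ar valuations. It is attained by Lemma~\ref{limit}(2). By the last assertion of Corollary~\ref{approx}, it is attained by a Koll\'ar valuation $w$.

Let $\mathcal B_0$ be any homogeneous basis of $V_0=\gr_wV$, and lift it to a basis $\mathcal B$ of $V$. Such a basis maximizes $w(\mathcal B)$, so $(w,\mathcal B)$ attains $c$. Let $u$ be a divisor over $X_w$, and compare $w$ with the valuations $w_\tau$ of Lemma~\ref{perturb}. Since $w_\tau(\fm)\geq w(\fm)$, we obtain
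\begin{equation}\label{basis}
A_{\Pi_w}(u)\geq\delta\,u(\mathcal B_0).
\end{equation}
By Lemma~\ref{tempered}, this holds for all tempered $u$ centred on $X_w$.

\emph{Step 3: a dimension count.} Suppose that $\Pi_w$ is not klt. By \eqref{basis}, there is a divisor $E$ over $X_w$ with $A_{\Pi_w}(E)=0$ and centre in $V(\fs(\Pi_w))$. Near a general point of $E$ there are analytic coordinates in which, up to a unit, one of the following holds:
\[\Pi_w=\partial_{z_1}\wedge\dots\wedge\partial_{z_r},\ \ E=\{z_n=0\};\qquad\quad
\Pi_w=z_r\,\partial_{z_1}\wedge\dots\wedge\partial_{z_r},\ \ E=\{z_r=0\}.\]
Let $L\subset E$ be the plane with coordinates $z_1,\dots,z_r$ in the first case and $z_1,\dots,z_{r-1}$ in the second. The map $L\to X_w$ has constant rank at most $r-1$. In the first case this is because all values of $\Pi_w$ vanish on $E$.

Let $v_1$ be the monomial valuation with weight $1$ on the coordinates of $L$ and weight $e$ on the others. It is divisorial, and $A_{\Pi_w}(v_1)\leq r$. A function vanishing to order $e$ on the image of $L$ has $v_1\geq e$. This imposes at most $e^{r-1}$ linear conditions. By \eqref{choice}, a basis of $V_0$ adapted to $v_1$ has average value at least $e/2$.

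Choose such a basis that is also adapted to the degree filtration. Its top components form a homogeneous basis $\mathcal B_0$. Corollary~\ref{transport} and \eqref{basis} give $r\geq\delta e/2$, which contradicts the choice of $e$.
\end{proof}

\section{The leaf through the vertex}
We call a leaf $W$ \emph{canonical} if $A_{\Pi_W}(Q)>0$ for every divisor $Q$ over $W$. We call it \emph{good} if, in addition, the holonomy group of $W^\circ$ is finite for a small representative of $W$.

\begin{lem}\label{codim}
If $W$ is canonical, then $W\setminus W^\circ$ has codimension at least two in $W$. The normalization $W^\nu$ is Gorenstein and canonical, and $\Pi_W^{-1}$ generates its canonical sheaf.
\end{lem}
\begin{proof}
Let $Q$ be a prime divisor of $W^\nu$. Choose $y_1,\dots,y_{r-1}\in\cO_W$ with independent differentials on $Q$. At a general point of $Q=\{s=0\}$, the derivation $\partial=\Pi_W(y,\cdot)$ is a unit times $s^{1-a}\partial_s$, where $a=A_{\Pi_W}(Q)\geq1$. By Seidenberg's theorem $\partial$ is regular on $W^\nu$, so $a=1$. If $g\in\cO_W$ has order $j>0$ along $Q$, then $\partial^jg\in\fs\cO_W$ does not vanish on $Q$. All the assertions follow.
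\end{proof}

\begin{prop}\label{leaf}
Let $\Pi$ be a homogeneous klt bracket of order $r<n$ on a Gorenstein klt cone $X$. There is an algebraic canonical leaf $W$ through the vertex, and the local fundamental group of $W^\circ$ at the vertex is finite.
\end{prop}
\begin{proof}
\emph{Step 1: existence.} At a general point of $X$, let $v_j$ be the monomial valuation with weight $1$ along the leaf and weight $j$ in the transverse directions. Then $A_\Pi(v_j)=r$, and the ideal $\{v_j\geq d\}$ has colength at most $d^r$ for $d\leq j$. Passing to top components preserves colength. So Corollaries~\ref{transport} and~\ref{approx} give Koll\'ar valuations $w_j$ at the vertex with
\[A_\Pi(w_j)\leq r+1,\qquad\dim_\bC R/\{w_j\geq d/2\}\leq d^r\quad(d\leq j).\]

Let $\psi$ be the function of type (b). Then $\psi(w_j)\to\infty$. Otherwise, along a subsequence, Izumi's inequality on $\bA^{r+1}$ would give $w_j(P(x_I))\leq C\deg P$ for fixed $I$ and $C$. The colengths above would then be at least a positive constant times $d^{r+1}$.

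Lemma~\ref{limit}(1) gives a divisor $E$ over $\Spec\widehat R_k$ with $A_\Pi(E)=0<\psi(E)$. Its centre is invariant because $A_\Pi(E)=0$. It is not contained in $V(\fs)$, by Proposition~\ref{positive}(1). All the forms $dx_I$ vanish on it, so its dimension is at most $r$. It is therefore a formal leaf.

By Proposition~\ref{positive}(2), this formal leaf is preserved by the action of $k^*$, so its ideal is homogeneous. Specializing from $k$ to $\bC$, we obtain an irreducible invariant algebraic subvariety $W\not\subset V(\fs)$ of dimension $r$ through the vertex. By the same proposition, $W$ has only one branch at each point.

Let $I$ be the ideal of $W$. The derivations \eqref{frame} define an integrable connection on $I/I^2$ over $W^\circ$. Let $\mathcal M$ be its generic fibre.

\emph{Step 2: $\mathcal M$ is regular along every prime divisor $Q$ of $W^\nu$.} Let $y\in W$ be the image of a general point of $Q$. Choose $w$ at $y$ by Proposition~\ref{degeneration}, and form the degeneration \eqref{rees}. Let $\mathcal W\subset\cX$ be the closure of $W\times\bC^*$. Lemma~\ref{specialize}, applied to $u_W$, gives a tempered valuation on $X_w$ that is positive on $\ini(I)$ and has $A_{\Pi_w}\leq0$. By Proposition~\ref{positive}(1), some component of $\mathcal W\cap X_w$ meets $\cX^\circ$.

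Let $\cO$ be a discrete valuation ring of the normalization of $\mathcal W$ above this component. By $\bC^*$-invariance, its valuation is a Gauss extension to $\bC(W)(t)$ of a divisorial valuation $w_0$ centred at $y$. The ideal of $\mathcal W$ generates an $\cO$-lattice in $\mathcal M\otimes\bC(W)(t)$. This lattice is stable under the derivations $\partial_i$ of a frame \eqref{frame} on $\cX^\circ$.

Let $\theta$ be a derivation of $\bC(W)$ that is logarithmic along $w_0$, and extend it by $\theta t=0$. It preserves $\cO$ and equals $\sum\theta(f_i)\partial_i$. Hence it preserves the lattice. Intersecting the lattice with $\mathcal M$ shows that $\mathcal M$ is regular along $w_0$. So it is regular on a general disc transverse to $w_0$, and this disc is centred at $y$. Theorem~\ref{connection}(1) proves the claim.

By Theorem~\ref{connection}(2), $\mathcal M$ is regular along every divisor over $W$.

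\emph{Step 3: $W$ is canonical.} Suppose that $Q$ is a divisor over $W$ with $a=A_{\Pi_W}(Q)\leq0$. Its centre lies in $V(\fs)$. Let $s$ be a uniformizer of $\cO_Q$ and $\theta_1,\dots,\theta_r$ a basis of its logarithmic derivations. Up to a unit, $\Pi_W=s^{-a}\theta_1\wedge\dots\wedge\theta_r$.

Put $u=u_W$. The frame \eqref{frame} lifts the derivations of $\bC(W)$ to $K_u$, and $\Pi_u$ is the lift of $\Pi_W$. Taking classes in degree $u(I)$ gives a map $\mathcal M\to K_u$ that commutes with these derivations. Since $u$ is a Rees valuation of $I$, the field $K_u$ is finite over the subfield generated by the image.

Choose a lattice in $\mathcal M$ that is stable under the $\theta_i$. Its image generates a graded $\cO_Q$-algebra in $K_u$, in which $s$ is not a unit. The $\theta_i$ preserve this algebra and the ideal $(s)$. Let $u'$ be an extension to $K_u$ of a Rees valuation of $(s)$. The $\theta_i$ are logarithmic along $u'$, so $A_{\Pi_u}(u')\leq a\,u'(s)\leq0$.

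Lemma~\ref{perturb} now gives divisorial valuations $u_\tau$ with $A_\Pi(u_\tau)\leq0$. For small $\tau$ they are non-negative on generators of $R$ and positive on generators of $\fs$. This contradicts the klt property of $\Pi$.

Thus $W^\nu$ is klt by Lemma~\ref{codim}. By Braun's theorem \cite{Bra21}, the local fundamental group of its smooth locus is finite. The set $W^\circ$ differs from that locus in codimension at least two.
\end{proof}

\section{Proof of the Frobenius theorem}
\subsection{From a leaf to first integrals}

\begin{prop}\label{reeb}
Let $\Pi$ be a regular bracket on a normal affine variety $X$. Suppose that $W$ is a good leaf at $x$, and that it is the only leaf at $x$. Let $T$ be a transversal to $W^\circ$ and $G$ the holonomy group. Then there is a holomorphic map $\Phi\colon(X,x)\to(Z,z)=T/G$ with the following properties.
\begin{enumerate}
\item Near each point of $W^\circ$ it has the form $\bD^r\times T\to T/G$.
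\item For some $f\colon X\to\bC^r$, the map $(f,\Phi)\colon(X,x)\to(\bC^r,0)\times(Z,z)$ is finite and surjective.
\item $\Phi^{-1}(z)=W$, and every branch of every fibre is a leaf.
\end{enumerate}
Every holomorphic first integral at $x$ is pulled back from $Z$.
\end{prop}
\begin{proof}
If $r=1$, then $x\in X^\circ$ by Lemma~\ref{codim}, and the statement is clear. Assume $r\geq2$. The $G$-invariant functions on $T$ continue along $W^\circ$ as single-valued first integrals. They define $\Phi$ on a neighbourhood of $W^\circ$, as in (1).

Choose general linear functions $f=(f_1,\dots,f_r)$ vanishing at $x$, and a product of small balls $B=B'\times B''\subset\bC^2\times\bC^{r-2}$. We may assume that $W$ is finite over a neighbourhood of $\overline B$, that $x$ is its only point over $0$, and that it is irreducible over $B$. Put $H=(B'\setminus\frac12\overline{B'})\times B''$. By Lemma~\ref{codim}, we may also assume that $W\cap f^{-1}(\overline H)\subset W^\circ$.

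This last set is compact. So, after shrinking $Z$, there is an open set $U\subset X^\circ$ on which $(f,\Phi)\colon U\to H\times Z$ is a finite branched covering, with $U\cap\Phi^{-1}(z)=W\cap f^{-1}(H)$. If its degree is $d$, it defines a holomorphic map $H\times Z\to\operatorname{Sym}^dX$. The target is affine. By the Hartogs theorem, the map extends to $B\times Z$.

Let $\mathcal U\subset X\times Z$ be the support of the resulting family of $0$-cycles. It is finite and open over $B\times Z$, and the map to $B$ is $f$. Each irreducible component of a fibre $\mathcal U_\zeta$ maps onto $B$, and so meets $U$. It is therefore invariant and not contained in $V(\fs)$. It also determines $\zeta$, as the value of $\Phi$ on its part over $H$. In particular $\mathcal U_z=W$.

If $p\in X^\circ$ or $p=x$, there is only one leaf at $p$. Hence $p$ lies in at most one $\mathcal U_\zeta$. So $\mathcal U\to X$ is finite at $(x,z)$ and generically injective. Since $X$ is normal and $\mathcal U$ has pure dimension $n$, it is an isomorphism of germs. The projection to $Z$ is the required extension of $\Phi$. Finally, any first integral at $x$ restricts to a $G$-invariant function on $T$.
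\end{proof}

\begin{lem}\label{plt}
In the situation of Proposition~\ref{reeb}, let $(\bD,0)\to(Z,z)$ be a disc with coordinate $t$. Let $Y$ be the normalization of $(X\times_Z\bD)_{\mathrm{red}}$, and let $S$ be its reduced central fibre. Near the points over $(x,0)$, the form $\Pi^{-1}\wedge dt/t$ generates $K_Y+S$, and $(Y,S)$ is plt.
\end{lem}
\begin{proof}
By (2), $Y$ has pure dimension $r+1$ and each component dominates $\bD$. Over $W^\circ$ it is locally the product of $\bD^r$ with a smooth curve, so the form is a generator there. Any prime divisor through a point over $(x,0)$ meets $S$ in dimension at least $r-1$. By Lemma~\ref{codim} it meets the part over $W^\circ$. This proves the first assertion.

The map $S^\nu\to W^\nu$ is \'etale in codimension one, and the different is zero. So $S^\nu$ is klt, and inversion of adjunction applies.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
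Suppose first that $K_\sF$ is Cartier, so that $\sF$ is locally given by a klt bracket $\Pi$. By Proposition~\ref{positive}(2), Lemma~\ref{codim} and Proposition~\ref{reeb}, it is enough to find a good leaf at $x$.

\emph{Step 1: $X$ is Gorenstein klt.} Take $w$ from Proposition~\ref{degeneration}, and form $\cX$ as in \eqref{rees}. Let $o$ be the vertex of $X_w$. Proposition~\ref{leaf} gives a leaf at $o$, which is a good leaf of $\cX$. Any leaf of $\cX$ at $o$ lies in $X_w$, because $t$ is a first integral. So this leaf is the only one, and Proposition~\ref{reeb} gives a map $\Phi$ on $(\cX,o)$.

The section $t\mapsto(x,t)$ of $X\times\bC^*\subset\cX$ tends to $o$. Apply Lemma~\ref{plt} to its image under $\Phi$. For general small $t$, the fibre $Y_t$ is klt near the points over $(x,t)$, and $\Pi^{-1}$ generates its canonical sheaf. So the fibre of $\Phi$ through $(x,t)$ gives a canonical leaf of $X\times\{t\}$. Its holonomy preserves the restriction of $\Phi$ to a transversal. That restriction is a finite map, so the holonomy group is finite.

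\emph{Step 2: images of good leaves.} Let $\pi\colon(Y,y)\to(X,x)$ be dominant and generically finite, with $\Pi$ klt on both sides. Let $L$ be a good leaf at $y$ with $L\cap\pi^{-1}(x)=\{y\}$. We claim that $W=\pi(L)$ is a good leaf.

It is an invariant germ of dimension $r$. Proposition~\ref{positive}(1), applied to the restriction of $u_L$ to $K$, shows that $W\not\subset V(\fs)$. It is canonical because $L\to W$ is finite. Over a dense Zariski open subset of $W^\circ$, this map is a finite covering, and first integrals pull back injectively along it. So a subgroup of finite index in $\pi_1(W^\circ)$ has trivial holonomy.

Applied to the canonical cover, this settles the case where $X$ is klt.

\emph{Step 3: $X$ is normal.} Take the model of Proposition~\ref{model}, and let $\pi\colon Y\to X$ be its canonical model over $X$ \cite{BCHM}. Then $Y$ is klt and $K_Y$ is $\pi$-ample. The bracket $\Pi$ is regular on $Y$, hence klt. So at each $y\in Y$ we have a good leaf $L_y$ and a map $\Phi_y$ to some $T/G$.

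The germ $T$ is $\bQ$-Gorenstein. Choose a $G$-invariant generator $\varpi$ of $mK_T$, for some $m>0$. Then $\eta_y=\Pi^{-m}\otimes\Phi_y^*\varpi$ is a meromorphic section of $mK_Y$ that generates it along $L_y^\circ$. The leaf $L_y$ is cut out set-theoretically by $n-r$ equations. Hence every prime divisor through $y$ meets $L_y^\circ$, by Lemma~\ref{codim}. So $\eta_y$ generates $mK_Y$ at $y$.

Cover $\pi^{-1}(x)$ by finitely many such neighbourhoods, with a common $m$. The transition functions $\eta_y/\eta_{y'}$ are first integrals. Let $F$ be an irreducible component of $\pi^{-1}(x)$, of dimension $d$. On a resolution of $F$, the class $c_1(mK_Y)^d$ is represented by a \v Cech cocycle of products of $d$ logarithmic differentials of transition functions. This class is non-zero by ampleness. So at some smooth point $y\in F$, lying on no other component, $d$ first integrals are local coordinates on $F$. They are constant on $L_y$. Hence $L_y\cap\pi^{-1}(x)=\{y\}$ as germs, and Step 2 applies.

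\emph{Step 4: $K_\sF$ is $\bQ$-Cartier.} Apply the previous case to the index one cover. Its Galois group acts on the ring of first integrals, that is, on $(Z,z)$. Taking quotients gives the theorem.\qed

\section{Proof of the theorem on minimal log discrepancies}
\begin{proof}[Proof of Theorem~\ref{main_mld}]
Write $A(E)=a(E,\sF,\Delta)+\varepsilon(E)$. Under the first hypothesis, the morphism of Proposition~\ref{model} is small, and the foliation on its source is leafwise klt. So we may assume that $\sF$ is leafwise klt, provided that we consider the infimum $\mu$ of $A(E)$ over the divisors with centre in a closed set $F$.

(1) Fix such a divisor $E$. We construct an analytic pair whose minimal log discrepancy lies in $[\mu,A(E)]$. Work near a general point of $E$, and let $\Phi\colon X\to Z$ be given by Theorem~\ref{main} at its image.

Suppose first that $E$ does not dominate $Z$. Resolve $Z$, and repeatedly blow up the image of $E$ near a general point. Each blow-up lowers the order along $E$ of the pullback of a volume form. So eventually $E$ dominates a divisor, with some multiplicity $e$. Take a polydisc around a general point of this divisor, and its $e$-fold cover branched along the divisor. We obtain a polydisc $Z'$ with coordinates $t,t_2,\dots,t_{n-r}$ and a map $Z'\to Z$ that is \'etale outside $P=\{t=0\}$.

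Let $X_1$ be the normalization of $(X\times_ZZ')_{\mathrm{red}}$. Let $S_1$ be the reduced preimage of $P$, and $\Delta_1$ the pullback of $\Delta$. The divisor $E$ lifts without ramification to a divisor over $X_1$. Its centre $\Gamma$ dominates $P$.

Let $\omega$ be a local, possibly multivalued, generator of $K_\sF$, and put
\[\Omega=\omega\wedge\frac{dt}{t}\wedge dt_2\wedge\dots\wedge dt_{n-r}.\]
Consider a general slice $(Y,S)$ of $(X_1,S_1)$ on which $t_2,\dots,t_{n-r}$ are constant. Near any point, $\Phi$ is the composite of the map of Theorem~\ref{main} at that point with a finite map. So Lemma~\ref{plt} applies to the slice, after passing to the index one cover and a ramified cover of the disc. The resulting cover of $Y$ is \'etale in codimension one outside $S$. It follows that $(Y,S)$ is plt and, after shrinking $Z'$, that $\Omega$ generates $K_{X_1}+S_1$.

Let $E'$ be a divisor over $X_1$ that dominates $P$. Along $E'$, the form $dt/t\wedge dt_2\wedge\dots\wedge dt_{n-r}$ is a non-vanishing logarithmic form defining the foliation. So the log discrepancy of $E'$ for $(X_1,S_1+\Delta_1)$ equals its foliated log discrepancy $A(E')$.

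The restriction of $\ord_{E'}$ to $K$ is integer valued and tempered. It is therefore a positive integer multiple of a divisor $E''$ over $X$. Indeed, on a smooth model, each blow-up of a centre of codimension at least two lowers its log discrepancy by at least one. Restriction does not increase foliated log discrepancies, so $A(E')\geq A(E'')\geq0$. If $E'$ has centre $\Gamma$, then $E''$ has centre in $F$, and $A(E')\geq\mu$.

In particular $\Delta_1$ contains no component of $S_1$, so its coefficients belong to $I$. The minimal log discrepancy of $(X_1,S_1+\Delta_1)$ along $\Gamma$ lies in $[\mu,A(E)]$. By generic smoothness of a log resolution, it is unchanged when we restrict to a general slice $Y$ and cut $\Gamma$ down to a point by general hypersurfaces. This gives a pair of dimension at most $r+1$.

If $E$ dominates $Z$, the same argument applies on a general fibre of $\Phi$, with $\Omega$ the product of $\omega$ and a volume form on $Z$. It gives a pair of dimension at most $r$.

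(2) Let $r=2$. Minimal log discrepancies of pairs of dimension at most two with DCC coefficients satisfy the ACC \cite{Ale93,HL23}. This includes analytic germs, which are algebraizable in these dimensions. The closure of an ACC set is an ACC set. So it remains to consider
\[a=\mld(y,Y,S+\Delta_Y),\]
where $Y$ is one of the threefold slices above and $y\in S$. Here $(Y,S)$ is plt, and $S$ is $\bQ$-Cartier because it is the irreducible support of $\dv t$.

Let $\Theta$ be the different of $\Delta_Y$ on $S$. Its coefficients lie in a DCC set depending only on $I$. Put $a'=\mld(y,S,\Theta)$. Adjunction gives $a\leq a'$, and it suffices to prove equality.

Suppose that $a<1$. By \cite{BCHM,Fuj22}, we can extract a single divisor computing $a$. It meets the strict transform of $S$ in a curve over $y$. The different has coefficient at least $1-a$ along this curve, so $a'\leq a$.

Suppose that $a'>1$. Then $S$ is smooth and $a'=2-\operatorname{mult}_y\Theta$. For general hypersurfaces $H_1,H_2\subset Y$ through $y$, the pair $(S,\Theta+(a'-1)H_1|_S+H_2|_S)$ is log canonical, as one sees by restricting to the smooth curve $H_2|_S$. By inversion of adjunction, so is $(Y,S+\Delta_Y+(a'-1)H_1+H_2)$. Hence $a\geq a'$.

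In the remaining case $1\leq a\leq a'\leq1$.
\end{proof}

\end{document}
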